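\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pa}{\partial}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Blow-up in the whole supercritical range]{On blow-up and energy concentration for defocusing wave systems in the whole supercritical range}
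\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the system $-\pa_t^2u+\Delta u=|u|^{p-1}u+\nabla G(u)$ for $u:\R^{1+d}\to\R^m$, where $G$ is of lower order. For every $d\geq3$ and every energy-supercritical $p$, we construct an arbitrarily small $G$, with convex total potential, for which smooth solutions blow up in finite time. Up to the endpoint, every front compression rate allowed by the conservation of energy occurs, and the singularity can fill any regular compact set of dimension less than $d-2-4/(p-1)$. We also construct solutions that concentrate an arbitrarily large fraction of their energy at one point. The number $m$ is large, and the case $G=0$ is not settled here.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the defocusing wave system
\begin{equation}\label{Eq.wave}
\Box u=\nabla F(u),\qquad F(v)=\frac{|v|^{p+1}}{p+1}+G(v),
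\end{equation}
where $u:\R^{1+d}\to\R^m$, $\Box=-\pa_t^2+\Delta$, $p>1$, and $G$ grows more slowly than $|v|^{p+1}$. Taking $G=0$ and $m=1$ or $m=2$ gives the real or the complex pure power equation. Smooth solutions conserve the integral of the energy density
\[
\mathfrak e[u]:=\tfrac12|\pa_tu|^2+\tfrac12|\nabla_xu|^2+F(u).
\]
The scaling of the leading part leaves $\dot H^{s_c}$ invariant, where $s_c:=\frac d2-\frac2{p-1}$. The problem is called subcritical, critical or supercritical according as $s_c<1$, $s_c=1$ or $s_c>1$. The last case means that $d\geq 3$ and $p>1+\frac4{d-2}$.

In three dimensions, global regularity for the pure power equation is due to J\"orgens \cite{Jorgens} when $p<5$, and to Struwe \cite{Struwe} and Grillakis \cite{Grillakis} when $p=5$; see \cite{Shatah-Struwe} for higher dimensions. The supercritical problem appears in Bourgain's list \cite{Bourgain}.

Following the work of Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} on the Schr\"odinger equation, Shao, Wei and Zhang \cite{SWZ-Euler,SWZ} constructed complex-valued blow-up for $d=4$, $p\geq29$ and for $d\geq5$, $p\geq17$, with $p$ odd. Buckmaster and Chen \cite{BC} reached $(d,p)=(4,7)$. These solutions undergo \emph{front compression}: their size is $(T-t)^{-2\beta/(p-1)}$ with $\beta>1$, and their leading order is an imploding relativistic fluid. Real-valued blow-up was obtained recently by Cadiot, Ionescu and Palasek \cite{CIP} for $(d,p)=(9,3),(7,5),(6,7)$ and in higher dimensions, and by Shao, Wei and Zhang \cite{SWZ-real} for $d\geq4$ and large odd $p$.

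A radial fluid profile of this kind can exist only if
\begin{equation}\label{Eq.Euler_range}
d-1>\beta(\ell+\sqrt\ell),\qquad \ell:=1+\frac4{p-1}.
\end{equation}
All the wave results just quoted lie in the range $d-1>\ell+\sqrt\ell$. This range omits the dimension $d=3$, the quintic equation in $d=4$, and the cubic equation in $d=5$. Whether blow-up extends to all $s_c>1$ is asked in \cite{CIP}. In the other direction, Tao \cite{Tao2016} obtained blow-up for $d=3$ and every $p>5$ by designing a positive potential $F$, homogeneous of degree $p+1$ near infinity. That theorem gives no information on the convexity of $F$ or on its distance from the power potential.

Our aim is to cover the whole supercritical range while keeping the leading nonlinearity equal to $|u|^{p-1}u$, and to find out which singularities then occur.

\subsection{Main results}

The perturbations we use satisfy
\begin{equation}\label{Eq.G}
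G\in C^\infty(\R^m),\quad G(v)=0\ \text{ for }|v|\leq M,\quad |\nabla^jG(v)|\leq C_j|v|^{p+1-\delta-(1-\sigma)j}\quad\forall\ j\geq0.
\end{equation}
Here $\delta>0$ is fixed, while $\sigma>0$ may be as small, and $M$ as large, as we wish.

A nonempty compact set $K\subset\R^d$ is \emph{$\alpha$-regular} if it carries a measure $\mathfrak m$ with $\mathfrak m(B(a,r))\asymp r^\alpha$ for $a\in K$ and $0<r\leq1$. Examples are finite sets ($\alpha=0$) and the usual self-similar Cantor sets. We write
\[
\cD:=\{(t,x):0\leq t<T,\ \dist(x,K)\leq T-t\}
\]
for the union of the backward light cones with vertices in $\{T\}\times K$.

\begin{theorem}\label{Thm.main}
Let $d\geq3$ and $p>1+\frac4{d-2}$. Let $K$ be $\alpha$-regular with $0\leq\alpha<2(s_c-1)$, and let
\begin{equation}\label{Eq.beta}
1<\beta<\frac{(d-\alpha)(p-1)}{2(p+1)},\qquad \delta:=\min\Big\{1,\frac{(p-1)(\beta-1)}{8\beta}\Big\}.
\end{equation}
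For each $\sigma\in(0,1)$ there are an integer $m$ and constants $C_j$ with the following property. For every $M\geq1$ there exist $G$ satisfying \eqref{Eq.G}, a time $T>0$, and a map $u$, smooth in a neighborhood of $\cD$, that solves \eqref{Eq.wave} on $\cD$ and obeys
\[
|u(t,x)|=(1+o(1))\,(T-t)^{-\frac{2\beta}{p-1}}\qquad\text{uniformly on $\cD$ as }t\uparrow T.
\]
\end{theorem}

The interval for $\beta$ in \eqref{Eq.beta} is nonempty exactly when $\alpha<2(s_c-1)$.

\begin{theorem}\label{Thm.concentration}
Let $d\geq3$, $p>1+\frac4{d-2}$ and $K=\{0\}$. There is $\delta=\delta(d,p)>0$ such that, for each $\sigma\in(0,1)$, there are $m$ and $C_j$ with the following property. For all $M\geq1$ and $\varepsilon>0$ there exist $G$ satisfying \eqref{Eq.G}, a time $T>0$, and a smooth solution $u$ of \eqref{Eq.wave} on $\cD$ with
\[
\lim_{t\uparrow T}\int_{|x|\leq T-t}\mathfrak e[u](t,x)\dd x=1.
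\]
Its Cauchy data on $\{|x|\leq T\}$ extend to $C_c^\infty(\R^d)$ data of total energy at most $1+\varepsilon$.
\end{theorem}

\begin{corollary}\label{Cor.main}
Let $d\geq3$, $p>1+\frac4{d-2}$ and $J\geq2$. There are $m$ and $\delta'>0$ such that for every $\varepsilon\in(0,1)$ one can find $G\in C^\infty(\R^m)$, vanishing on the unit ball, with
\begin{equation}\label{Eq.small}
|\nabla^jG(v)|\leq\varepsilon|v|^{p+1-\delta'-j}\qquad(0\leq j\leq J),
\end{equation}
and data in $C_c^\infty(\R^d;\R^m)$ for which \eqref{Eq.wave} has no global $C^2$ solution. The potential is convex: $\nabla^2F(v)\geq(1-\varepsilon)|v|^{p-1}I$.
\end{corollary}

We add some comments on these statements.

\begin{enumerate}
\renewcommand{\labelenumi}{\theenumi.}
\item We fall short of the pure power equation. The term $G$ is built together with the solution, $m$ grows as $\sigma\to0$, and the order $p-\delta$ of $\nabla G$ is still supercritical. The results show that no argument which is stable under the perturbations \eqref{Eq.small}, and applies to all $m$, can prove global regularity for any supercritical pair $(d,p)$. This includes $(3,7)$, $(4,5)$ and $(5,3)$, and it includes arguments that use convexity of the potential.

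\item The upper bound on $\beta$ is optimal up to the endpoint. For $F\gtrsim|v|^{p+1}$, the energy in the time slices of $\cD$ is non-increasing, and these slices have volume $\gtrsim(T-t)^{d-\alpha}$. The rate in Theorem \ref{Thm.main} therefore forces $2\beta(p+1)/(p-1)\leq d-\alpha$. In particular, front compression on $K$ requires $\alpha<2(s_c-1)$.

\item For one point, \eqref{Eq.beta} reads $d>\beta(\ell+1)$, to be compared with \eqref{Eq.Euler_range}. Thus the restriction \eqref{Eq.Euler_range}, which excludes $d=3$, disappears once lower order terms may move energy between different waves.

\item For the self-similar profiles in \cite{Tao2016,SWZ,CIP}, the energy in the backward cone tends to zero. In Theorem \ref{Thm.concentration} a fraction at least $1/(1+\varepsilon)$ of the total energy collapses to a point. The potential energy in the cone does tend to zero, as the Morawetz estimate requires.

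\item As in \cite{SWZ}, we describe the solution only in the domain of dependence $\cD$. After the data are extended to $\R^d$, a singularity might form earlier outside $\cD$.
\end{enumerate}

The proofs are reduced in Section \ref{Sec.Roadmap} to Propositions \ref{Prop.tensor}, \ref{Prop.map} and \ref{Prop.potential}. We first replace the imploding fluid by a conserved stress tensor, obtained from a shell that is driven inward by the recoil of its own radiation (Section \ref{Sec.Tensor}). We then realize this tensor by finitely many families of fast waves on the mass shell of the power nonlinearity (Section \ref{Sec.Map}). The remaining error is of lower order and is the gradient of a function of $u$ (Section \ref{Sec.Potential}).

\subsection{Related constructions}

The general scheme of prescribing the stress tensor, realizing it by a map, and reading off the potential from that map is due to Tao \cite{Tao2016,Tao2018}. Producing a positive tensor by rotating waves goes back to Nash \cite{Nash}; it is also central to convex integration for fluids \cite{DS} and to high-frequency limits in relativity \cite{Burnett}. The shell is a variant of the photon rocket \cite{Kinnersley}. The front compression scaling and the summation of a formal series with time cutoffs follow \cite{SWZ}. For the focusing equation, blow-up on Cantor sets was shown by Killip and Visan \cite{KV}.

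Here the waves must be placed on the mass shell, and the map must be embedded with an arbitrarily small polynomial loss. These two requirements make $G$ of lower order together with as many derivatives as we wish.

\subsection{Notations and conventions}

\begin{itemize}
\item We work with $s:=T-t$ and $z=(s,x)$; the equation is unchanged by this reflection. We write $r=|x|$ and $D=(\pa_s,\nabla_x)$.
\item Greek indices run from $0$ to $d$ and are raised with $g=\operatorname{diag}(-1,1,\dots,1)$. For a symmetric tensor $E$ we set
\[
\tr E:=g^{\mu\nu}E_{\mu\nu},\qquad(\Div E)_\nu:=\pa^\mu E_{\mu\nu}-\tfrac12\pa_\nu\tr E.
\]
Inequalities between tensors are inequalities between symmetric matrices. A tensor $\cT$ is \emph{conserved} if $\pa^\mu\cT_{\mu\nu}=0$.
\item For a map $u$ we put $E[u]_{\mu\nu}:=\pa_\mu u\cdot\pa_\nu u$. We identify $\C$ with $\R^2$.
\item Given $\beta>1$, we set
\[
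R:=s^{-\frac{2\beta}{p-1}},\qquad\omega:=s^{-\beta},\qquad\lambda:=\frac{2\beta(p+1)}{p-1}.
\]
Thus $\omega^2=R^{p-1}$ and $\omega^2R^2=R^{p+1}=s^{-\lambda}$.
\item $\Omega_i:=\{0<s<s_0,\ \dist(x,K)<is\}$ for $i=2,3,4$. The small number $s_0$ may be decreased finitely many times.
\item Implicit constants may depend on the fixed parameters and on the order of differentiation. They never depend on $z$, $T$ or $M$.
\end{itemize}

\section{A roadmap of the proof}\label{Sec.Roadmap}

\subsection{The leading order tensor}

Every smooth map satisfies
\begin{equation}\label{Eq.identity}
\Box u\cdot\pa_\nu u=(\Div E[u])_\nu.
\end{equation}
So a solution of \eqref{Eq.wave} has $\Div E[u]=D(F(u))$. We look for solutions with $|u|\approx R$ that consist of waves with $\Box u\approx\omega^2u$. For these, $F(u)\approx s^{-\lambda}/(p+1)$ and $\tr E[u]\approx-s^{-\lambda}$. This motivates the following definition.

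\begin{definition}
Let $K$ be compact and nonempty, $\beta>1$ and $\epsilon\geq0$. A smooth symmetric tensor $\bar E=s^{-\lambda}e$ on $\Omega_4$ is \emph{admissible with loss $\epsilon$} if
\begin{gather}
\tr e=-1,\qquad\Div\bar E=\frac{D(s^{-\lambda})}{p+1},\label{Eq.adm1}\\
e\gtrsim I,\qquad|D^je|\lesssim s^{-\epsilon-(1+\epsilon)j}\quad\forall\ j\geq0.\label{Eq.adm2}
\end{gather}
\end{definition}

\begin{proposition}\label{Prop.tensor}
\begin{enumerate}[(i)]
\item If $K$ is $\alpha$-regular and $\lambda<d-\alpha$, there is an admissible tensor with loss $0$.
\item Let $K=\{0\}$ and $a>0$. On $\Omega_4$ there is a smooth, conserved, traceless tensor $\cT^c\geq0$ such that
\[
|D^j\cT^c|\lesssim s^{-d-a-(1+a)j},\qquad|\cT^c|\lesssim s^{a-d}\ \text{ for }r\geq s,\qquad\lim_{s\to0}\int_{r\leq s}\cT^c_{00}\dd x=1.
\]
\end{enumerate}
\end{proposition}

\subsection{The approximate solution}

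Let $\delta$ be given by the formula in \eqref{Eq.beta}, and put $\Lambda:=\omega R^\sigma$.

\begin{proposition}\label{Prop.map}
Let $\sigma\in(0,1)$, and let $\bar E$ be admissible with loss
\begin{equation}\label{Eq.loss}
\epsilon\leq\min\Big\{\frac{\beta-1}8,\ \frac{4\beta\sigma}{p-1}\Big\}.
\end{equation}
Then there is a smooth map $u=(P,Q):\Omega_2\to\R^{m_1}\times\R^{m_2}=\R^m$ with the following properties.
\begin{enumerate}[(a)]
\item $\Box u\cdot\pa_\nu u=\pa_\nu(s^{-\lambda})/(p+1)$ for all $\nu$, and $E[u]-\bar E$ is bounded.
\item For all $j\geq0$,
\[
|D^ju|\lesssim R\Lambda^j,\quad|D^j(|u|^2-R^2)|\lesssim R^{2-\delta}\Lambda^j,\quad|D^j(\Box u-\omega^2u)|\lesssim R^{p-\delta}\Lambda^j.
\]
\item $|D^jP|\lesssim R\omega^j$ for all $j\geq0$, and $E[P]\gtrsim\omega^2R^2I$.
\item There is $c_0>0$ such that, for $z,z'\in\Omega_2$,
\[
|u(z)-u(z')|\leq c_0R(s)^{1-\sigma}\quad\Longrightarrow\quad\omega(s)|z-z'|\lesssim\frac{|u(z)-u(z')|}{R(s)}.
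\]
\end{enumerate}
\end{proposition}

Property (b) says that $u$ solves the pure power equation to leading order. Property (a) is the exact compatibility condition for the error to be a gradient. Properties (c) and (d) say that $u$ is an embedding, quantitatively.

\subsection{The lower order potential}

\begin{proposition}\label{Prop.potential}
Let $u$ be as in Proposition \ref{Prop.map}. There are $T_0>0$ and constants $C_j$ such that, for every $T\leq T_0$, some $G$ satisfying \eqref{Eq.G} with $M=R(T)/2$ gives
\[
\Box u=\nabla F(u),\qquad F(u)=\frac{s^{-\lambda}}{p+1}\qquad\text{on }\cD=\{0<s\leq T,\ \dist(x,K)\leq s\}.
\]
\end{proposition}

\subsection{Proof of main results}

\begin{proof}[Proof of Theorem \ref{Thm.main}]
The upper bound in \eqref{Eq.beta} says that $\lambda<d-\alpha$. Apply Propositions \ref{Prop.tensor} (i), \ref{Prop.map} and \ref{Prop.potential} in turn, with $T$ so small that $R(T)\geq2M$. Property (b) gives $|u|^2=R^2(1+O(R^{-\delta}))$.
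\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm.concentration}]
Put $\beta_*:=\frac{d(p-1)}{2(p+1)}>1$. For small $a>0$, define $\beta$ by $\lambda=d-a$. Then $\beta\to\beta_*$ as $a\to0$. Fix $a$ so small that $\beta\geq(1+\beta_*)/2$ and that \eqref{Eq.loss} holds with $\epsilon=2a$. The first condition bounds $\delta$ from below by a positive number depending only on $(d,p)$; we use that number in \eqref{Eq.G}.

Let $\bar E_0$ be given by Proposition \ref{Prop.tensor} (i) with $K=\{0\}$, and set $\bar E:=\bar E_0+\cT^c$. Since $\cT^c$ is conserved, traceless and nonnegative, $\bar E$ is admissible with loss $2a$. Let $u$ and $G$ be given by Propositions \ref{Prop.map} and \ref{Prop.potential}. Tracelessness gives $\frac12\sum_\mu\cT^c_{\mu\mu}=\cT^c_{00}$. Hence, on $\cD$,
\[
\mathfrak e[u]=\tfrac12\sum_\mu E[u]_{\mu\mu}+F(u)=\cT^c_{00}+O(s^{a-d}).
\]
The energy in $\{r\leq s\}$ therefore tends to $1$ as $s\to0$.

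Multiply $(u,\pa_tu)$ at $s=T$ by $\zeta(x/T)$, where $\zeta\in C_c^\infty(B(0,2);[0,1])$ equals $1$ on the closed unit ball. For $T\leq r\leq2T$ the new energy density is $O(T^{a-d})$, because there $|Du|^2\lesssim T^{a-d}$ and $R^2T^{-2}\leq R^{p+1}=T^{a-d}$. So the total energy tends to $1$ as $T\to0$, and it remains to take $T$ small.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor.main}]
Use Theorem \ref{Thm.main} with $K=\{0\}$, any $\beta$ in \eqref{Eq.beta}, and $\sigma=\delta/(2J)$. Put $\delta':=\delta/4$. For $j\leq J$ and $|v|\geq M$, \eqref{Eq.G} gives
\[
|\nabla^jG(v)|\leq C_jM^{-\delta/4}|v|^{p+1-\delta'-j}.
\]
This is \eqref{Eq.small} when $M$ is large. The Hessian of $|v|^{p+1}/(p+1)$ is at least $|v|^{p-1}I$, which proves the convexity bound.

Ext $(u,\pa_tu)|_{t=0}$ from $\{|x|\leq T\}$ to compactly supported smooth data. Since $\nabla F$ is locally Lipschitz, a global $C^2$ solution with these data would coincide with $u$ on $\cD$ by finite speed of propagation. This is impossible, because $u$ is unbounded on the bounded set $\cD$.
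\end{proof}

\section{The leading order tensor}\label{Sec.Tensor}

In this section we prove Proposition \ref{Prop.tensor}. We write tensors with upper indices; lowering both indices preserves positivity and the $00$ component. Let $n=x/r$, let $\Pi$ be the orthogonal projection of $\R^{1+d}$ onto the spatial vectors perpendicular to $n$, and let $l:=(1,-n)$.

\subsection{A radiating shell}

Let $r_*$ be smooth on $(0,s_*)$, where $s_*\leq\infty$. Assume that $r_*(0+)=0$, $Z:=r_*'\in(0,1)$ and $Z'\leq0$. Let $\mathcal E>0$ and $q$ be given by
\begin{equation}\label{Eq.shell_ODE}
\frac{\mathcal E'}{\mathcal E}=\frac{1-Z}{r_*}-\frac{Z'}{1+Z},\qquad q(s+r_*(s))=\frac{\mathcal E'(s)}{1+Z(s)}>0.
\end{equation}
Let $\varsigma$ be the inverse function of $s\mapsto s+r_*(s)$. On $\{0<s+r<s_*\}$ define the tensor-valued measure
\begin{equation}\label{Eq.shell}
\cT[r_*]:=\frac{\mathcal E(s)\,\delta_0(r-r_*(s))\,\mathbf 1_{s>0}\,\mathcal A+q(s+r)\,\mathbf 1_{s<\varsigma(s+r)}\,l\otimes l}{|S^{d-1}|\,r^{d-1}},
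\end{equation}
where $\delta_0$ is the Dirac mass and
\[
\mathcal A:=(1,Zn)\otimes(1,Zn)+\frac{1-Z^2}{d-1}\,\Pi.
\]
The first term is a shell of massless particles with energy $\mathcal E$. The second term is radiation, which moves outward in the original time $t$.

\begin{lemma}\label{Lem.shell}
$\cT[r_*]$ is nonnegative, traceless and conserved.
\end{lemma}

\begin{proof}
Both $\mathcal A$ and $l\otimes l$ are nonnegative and traceless. We must show that $\langle\cT^{\mu\nu},\pa_\mu X_\nu\rangle=0$ for every test field $X$. Averaging over $O(d)$, we may assume that $X=(f,hn)$ with $f,h$ functions of $(s,r)$. Then
\begin{align*}
\mathcal A^{\mu\nu}\pa_\mu X_\nu&=(\pa_s+Z\pa_r)f+Z(\pa_s+Z\pa_r)h+(1-Z^2)h/r,\\
l^\mu l^\nu\pa_\mu X_\nu&=(\pa_s-\pa_r)(f-h).
\end{align*}
In the following integrals $f$ and $h$ are evaluated at $(s,r_*(s))$. Integrating by parts along the shell and using \eqref{Eq.shell_ODE}, we find that the shell contributes
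\[
\int\Big[-\mathcal E'(f+Zh)+\mathcal E\Big(\frac{1-Z^2}{r_*}-Z'\Big)h\Big]\dd s=-\int\mathcal E'(f-h)\dd s.
\]
Integrating along the lines $s+r=\text{const}$, which end on the shell, we find that the radiation contributes
\[
\int q(s+r_*)(1+Z)(f-h)\dd s=\int\mathcal E'(f-h)\dd s.
\]
The two contributions cancel.
\end{proof}

\subsection{Self-similar tensors}

Let $\mathcal O:=\{s+r>0\}$. This is the complement of a closed solid light cone, and it is invariant under the identity component of the Lorentz group.

\begin{lemma}\label{Lem.selfsimilar}
For every $\eta>0$ there is a smooth, conserved, traceless tensor $\cT^\eta\geq0$ on $\mathcal O$, homogeneous of degree $\eta-d$, such that $\cT^\eta\gtrsim s^{\eta-d}I$ for $r\leq5s$.
\end{lemma}

\begin{proof}
Take $r_*=Zs$ with $Z=1/(1+\eta)$, and $\mathcal E=s^\eta$. Then \eqref{Eq.shell_ODE} holds, and $\cT[r_*]$ is a measure on $\mathcal O$, homogeneous of degree $\eta-d$.

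Let $\mathbb H:=\{U:g(U,U)=-1,\ U^0>0\}$. For $U\in\mathbb H$, let $\cT_U$ be the image of $\cT[r_*]$ under a Lorentz transformation in the identity component that sends $(1,0)$ to $U$. By rotational symmetry it depends only on $U$. Write $s_U,r_U,l_U$ for $s,r,l$ in the frame with time axis $U$. For $0\leq\varphi\in C_c^\infty(\mathbb H)$ set
\[
\cT^\eta:=\int_{\mathbb H}\varphi(U)\,\cT_U\dd U,
\]
where $\mathrm dU$ is the invariant measure. This tensor is nonnegative, traceless, conserved and homogeneous.

\textbf{Step 1.} Smoothness. In the open set $\{(z,U):z\in\mathcal O,\ r_U>Zs_U\}$, only the radiation is present, and $\cT_U(z)$ is smooth in $(z,U)$. If $z\in\mathcal O$ and $s\leq r$, then $s_U\leq r_U$ in every frame, so $(z,U)$ belongs to this set for every $U$. As $\supp\varphi$ is compact, $\cT^\eta$ is smooth near such a point $z$.

In $\{s>r\}$, the Lorentz generators and $z\cdot D$ span the tangent space. A Lie derivative of $\cT^\eta$ along a Lorentz generator replaces $\varphi$ by a derivative of $\varphi$, and $z\cdot D$ acts as multiplication by $\eta-d$. Hence all derivatives of $\cT^\eta$ are locally finite measures there, and $\cT^\eta$ is smooth.

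\textbf{Step 2.} Positivity. Fix $z\in\mathcal O$. Choose $U_0$ with $r_{U_0}>Zs_{U_0}$ at $z$; for timelike $z$ a large boost achieves this. For $U$ near $U_0$, the tensor $\cT_U(z)$ is a positive multiple of $l_U\otimes l_U$, and
\[
z+r_Ul_U=(s_U+r_U)U.
\]
Let $l'$ be a null vector close to $l_{U_0}$, and let $U'\in\mathbb H$ be parallel to $z+r_{U_0}l'$. Then $U'$ is close to $U_0$. Both $l'$ and $l_{U'}$ are null vectors in the timelike plane spanned by $z$ and $U'$. That plane contains exactly two null directions, so by continuity $l'$ is parallel to $l_{U'}$.

Thus the directions of $l_U$, for $U$ in any neighborhood of $U_0$, fill a neighborhood of that of $l_{U_0}$ in the sphere of null directions. They lie in no hyperplane. Therefore $\cT^\eta(z)$ is positive definite whenever $\varphi(U_0)>0$. By compactness of $\{s=1,\ r\leq5\}$, a finite sum of such functions $\varphi$ works at all points of this set. Homogeneity finishes the proof.
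\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop.tensor} (i)]
Let $\eta:=d-\alpha-\lambda>0$, and define
\[
S(s,x):=\int_K\cT^\eta(s,x-y)\dd\mathfrak m(y),\qquad s>0.
\]
This tensor is smooth, conserved and traceless. By homogeneity, $|D^j\cT^\eta|\lesssim(s+r)^{\eta-d-j}$ for $s>0$. We also have $\mathfrak m(B(x,\rho))\lesssim\rho^\alpha$ for all $x$ and $\rho>0$. Summing over dyadic annuli, and using $\eta-d+\alpha=-\lambda<0$, we obtain $|D^jS|\lesssim s^{-\lambda-j}$.

For $z\in\Omega_4$, choose $y_0\in K$ with $|x-y_0|<4s$. Keeping only $y\in B(y_0,s)$ in the integral gives $S\gtrsim s^{-\lambda}I$.

Now let $e^0:=\operatorname{diag}(b,b',\dots,b')$, where $b:=\frac{p-1}{2(p+1)}$ and $b':=\frac{b-1}d$. Then $\tr e^0=-1$, and
\[
\Div(s^{-\lambda}e^0)=\Big(\frac12-b\Big)D(s^{-\lambda})=\frac{D(s^{-\lambda})}{p+1}.
\]
For a large constant $A$, the tensor $\bar E:=AS+s^{-\lambda}e^0$ satisfies \eqref{Eq.adm1} and \eqref{Eq.adm2} with $\epsilon=0$.
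\end{proof}

\subsection{A tensor that concentrates energy}

\begin{proof}[Proof of Proposition \ref{Prop.tensor} (ii)]
For $\theta\in[1,2]$ and small $s$, let $r_\theta(s):=s-\theta s^{1+a}$. Then $Z=1-\theta(1+a)s^a\in(0,1)$ and $Z'\leq0$. The right side of the first equation in \eqref{Eq.shell_ODE} is $O(s^{a-1})$, hence integrable at $0$. We normalize $\mathcal E_\theta(0+)=1$. The explicit formulas give, for all $i,j\geq0$,
\[
|\pa_\theta^i\pa_s^j\mathcal E_\theta(s)|\lesssim s^{-j},\qquad|\pa_\theta^i\pa_v^jq_\theta(v)|\lesssim v^{a-1-j}.
\]

Fix $0\leq\varphi\in C_c^\infty((1,2))$ with $\int\varphi=1$, and set $\cT^c:=\int\varphi(\theta)\cT[r_\theta]\dd\theta$. By Lemma \ref{Lem.shell}, this tensor is nonnegative, traceless and conserved. With $\Theta:=(s-r)s^{-1-a}$, we have on $\Omega_4$
\[
|S^{d-1}|r^{d-1}\cT^c=s^{-1-a}\varphi(\Theta)\,\mathcal E_\Theta(s)\,\mathcal A|_{\theta=\Theta}+l\otimes l\int_\Theta^\infty\varphi(\theta)q_\theta(s+r)\dd\theta.
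\]
Both terms vanish for $r\leq s/2$, and $|D^j\Theta|\lesssim s^{-(1+a)j}$ where $\Theta\in[1,2]$. Hence $\cT^c$ is smooth and obeys the stated derivative bounds.

The first term is supported in $\{r<s\}$. The second contributes $O(s^{a-d})$ to $\cT^c$. Consequently
\[
\int_{r\leq s}\cT^c_{00}\dd x=\int\varphi(\theta)\mathcal E_\theta(s)\dd\theta+O(s^a)\longrightarrow1.\qedhere
\]
\end{proof}

\section{The approximate solution}\label{Sec.Map}

In this section we prove Proposition \ref{Prop.map}. Put
\[
\gamma:=\frac{\beta-1}2,\qquad h:=s^{1+\gamma},\qquad\text{so that}\qquad\frac hs=\frac1{\omega h}=s^\gamma.
\]
The length $h$ lies between the wavelength $1/\omega$ and the size $s$ of the cone. By \eqref{Eq.loss} and the definition of $\delta$,
\begin{equation}\label{Eq.exponents}
\epsilon\leq\gamma/4,\qquad\omega s^{-\epsilon/2}\leq\Lambda,\qquad s^{\gamma/2}+R^{-1}\leq2R^{-\delta}.
\end{equation}
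We write $f\in\cS^k$ if $|D^jf|\lesssim s^kh^{-j}$ on $\Omega_3$ for all $j\geq0$. We call $f$ \emph{flat} if $f\in\cS^k$ for every $k$. For families of functions, membership in $\cS^k$ is always uniform in the index.

\subsection{Two elementary lemmas}

A covector $k$ is called \emph{unit} if $\tr(k\otimes k)=-1$.

\begin{lemma}\label{Lem.decomposition}
Let $e$ be positive definite with $\tr e=-w<0$. Then there are unit covectors $k_1,\dots,k_{2d}$ with $e=\frac w{2d}\sum_ik_i\otimes k_i$. They satisfy $|k_i|^2\lesssim|e|/w$.
\end{lemma}

\begin{proof}
We may assume $w=1$. Since $e$ is positive definite, $e$ and $g$ can be diagonalized simultaneously. So in some Lorentz frame $e=\operatorname{diag}(e_0,\dots,e_d)$, with $e_i>0$ and $e_0=1+\sum_{i\geq1}e_i$. In this frame, take
\[
k=\big(\sqrt{1+de_i},\ \pm\sqrt{de_i}\,\mathbf e_i\big),\qquad1\leq i\leq d,
\]
where $\mathbf e_i$ are the spatial basis vectors. The bound follows by summing the diagonal entries of the identity in the original frame.
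\end{proof}

The tensors in Lemma \ref{Lem.decomposition} form an open set. We may therefore fix unit covectors $\hat k_1,\dots,\hat k_N$ such that the $\hat k_j\otimes\hat k_j$ are a basis of the symmetric tensors. Let $L_j$ be the dual basis, and put $\hat e:=\sum_j\hat k_j\otimes\hat k_j$. Thus
\begin{equation}\label{Eq.basis}
\sum_jL_j(H)\,\hat k_j\otimes\hat k_j=H,\qquad\sum_jL_j(H)=-\tr H,\qquad\tr\hat e=-N.
\end{equation}

\begin{lemma}\label{Lem.partition}
Let $O$ be an open subset of a convex open set $O'\subset\R^n$. Let $\varrho:O'\to(0,\infty)$ be Lipschitz with constant at most $1/100$. Then there are points $z_c\in O$ and nonnegative $\chi_c\in C^\infty(O)$, supported in $B(z_c,\varrho(z_c))$, such that
\[
\sum_c\chi_c^2=1,\qquad|\nabla^j\chi_c|\lesssim\varrho^{-j}.
\]
The family is locally finite. It can be split into boundedly many classes, each consisting of functions with disjoint supports.
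\end{lemma}

\begin{proof}
Choose a maximal family of points of $O$ for which the balls $B(z_c,\varrho(z_c)/10)$ are disjoint. Then the balls $B(z_c,\varrho(z_c)/2)$ cover $O$. If two of the balls $B(z_c,\varrho(z_c))$ meet, their radii are comparable; hence each of them meets boundedly many others. Take rescaled bump functions $b_c$, equal to $1$ on the half-size balls, and set $\chi_c:=b_c(\sum_{c'}b_{c'}^2)^{-1/2}$. A greedy coloring gives the classes.
\end{proof}

\subsection{Construction of the waves}

For real functions $a$ and $\Phi$ we have
\begin{gather}
E[a\ee^{\ii\Phi}]=a^2D\Phi\otimes D\Phi+Da\otimes Da,\label{Eq.Gram}\\
\Box(a\ee^{\ii\Phi})=\big(-a\,\pa^\mu\Phi\pa_\mu\Phi+2\ii\,\pa^\mu\Phi\pa_\mu a+\ii a\Box\Phi+\Box a\big)\ee^{\ii\Phi}.\label{Eq.Box}
\end{gather}
We use three families of such waves. A small constant $w>0$ will be fixed below.

\smallskip
\textbf{Step 1.} Waves that record the position. Fix an integer $L>(p-1)/\sigma$. For $n\geq1$ put
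\[
s_n:=2^{-n},\qquad\omega_n:=\omega(s_n),\qquad\vartheta_n:=R(s_n)^{-\sigma/2}<1.
\]
Choose a smooth $\psi\geq0$, supported in $[-\frac34,\frac34]$, with $\sum_{n\in\Z}\psi(\cdot+n)^2=1$. Set $\psi_n(s):=\psi(n+\log_2s)$. Consider the $N_1:=1+2d(L+1)$ vectors
\begin{equation}\label{Eq.xi}
\xi=0,\qquad\xi=\pm\vartheta_n^l\mathbf e_i\quad(0\leq l\leq L,\ 1\leq i\leq d).
\end{equation}
We label them by $0$ and $(\pm,l,i)$, independently of $n$. Define
\[
\Phi_{n,\xi}:=\omega_n\,\xi\cdot x+\int_{s_n}^s\big(\omega(s')^2+\omega_n^2|\xi|^2\big)^{1/2}\dd s'.
\]
Then $D\Phi_{n,\xi}=\omega k_{n,\xi}(s)$ with $k_{n,\xi}$ unit, and $|\pa_s^jk_{n,\xi}|\lesssim s^{-j}$ on $\supp\psi_n$. For each label and each parity $\iota\in\{0,1\}$, let $P$ have the complex component
\[
\sqrt w\,R\sum_{n\equiv\iota\ (\mathrm{mod}\ 2)}\psi_n\,\ee^{\ii\Phi_{n,\xi}}.
\]
The terms of this sum have disjoint supports. Put
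\[
B(s):=w\sum_n\psi_n^2\sum_\xi k_{n,\xi}\otimes k_{n,\xi}.
\]
Then $\tr B=-wN_1$ and $|\pa_s^jB|\lesssim ws^{-j}$. The terms with $\xi=0$ and $\xi=\pm\mathbf e_i$ show that $B\gtrsim wI$. By \eqref{Eq.Gram}, $E[P]\geq\omega^2R^2B$. This proves property (c).

By \eqref{Eq.adm2}, we can fix $w$ so small that $e-B-w\hat e$ is positive definite on $\Omega_4$, and that $w_0:=1-w(N_1+N)\geq\frac12$.

\smallskip
\textbf{Step 2.} Waves that carry the tensor. Apply Lemma \ref{Lem.partition} with $O=\Omega_3$, $O'=\{0<s<s_0\}$ and $\varrho=h$. Write $z_c=(s_c,x_c)$ and $\omega_c:=\omega(s_c)$. For small $s_0$, the segment from $z_c$ to any point of $\supp\chi_c$ lies in $\Omega_4$.

The tensor $e(z_c)-B(s_c)-w\hat e$ is positive definite, with trace $-w_0$. Lemma \ref{Lem.decomposition} gives unit covectors $k_{c,i}$ with
\[
\frac{w_0}{2d}\sum_{i=1}^{2d}k_{c,i}\otimes k_{c,i}=e(z_c)-B(s_c)-w\hat e,\qquad|k_{c,i}|\lesssim s_c^{-\epsilon/2}.
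\]
We use the waves
\begin{equation}\label{Eq.main_waves}
\sqrt{w_0/(2d)}\,R\chi_c\,\ee^{\ii\omega_ck_{c,i}\cdot z},\qquad1\leq i\leq2d.
\end{equation}
Here $k\cdot z=k_\mu z^\mu$.

\smallskip
\textbf{Step 3.} Waves that correct the error. Let $\varpi\in C_c^\infty(\R)$ satisfy $\varpi(y)=\sqrt{w+y}$ for $|y|\leq w/2$. For a symmetric tensor $H\in\cS^{\gamma/2}$, to be chosen in Lemma \ref{Lem.H}, we use the waves
\begin{equation}\label{Eq.correctors}
\varpi(L_j(H))\,R\chi_c\,\ee^{\ii\omega_c\hat k_j\cdot z},\qquad1\leq j\leq N.
\end{equation}

\smallskip
For each $i$ in \eqref{Eq.main_waves}, and each $j$ in \eqref{Eq.correctors}, we add up the waves whose cells belong to one class of Lemma \ref{Lem.partition}. Each such sum is one complex component. Together with $P$, these finitely many components form a map $U$ on $\Omega_3$. Within each component the waves have disjoint supports.

\begin{lemma}\label{Lem.H}
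There is $H\in\cS^{\gamma/2}$ such that, after decreasing $s_0$, the tensor $E[U]-\bar E$ is flat. Moreover $|U|^2=R^2(1-\tr H)$.
\end{lemma}

\begin{proof}
Let $I(H):=s^\lambda\sum Da\otimes Da$, where $a$ runs through the amplitudes of all three families. Put $m_0:=\sum_c\chi_c^2(\omega_c/\omega)^2\in1+\cS^\gamma$. Where $\max_j|L_j(H)|\leq w/2$, \eqref{Eq.basis} and \eqref{Eq.Gram} give
\[
s^\lambda E[U]=B+\sum_c\chi_c^2\frac{\omega_c^2}{\omega^2}\big(e(z_c)-B(s_c)\big)+m_0H+I(H).
\]
Hence $s^\lambda(E[U]-\bar E)=m_0\big(H-\cN(H)\big)$, where
\[
\cN(H):=\frac{H^0-I(H)}{m_0},\qquad H^0:=\sum_c\chi_c^2\Big[e-B-\frac{\omega_c^2}{\omega^2}\big(e(z_c)-B(s_c)\big)\Big].
\]

By \eqref{Eq.adm2}, on $\supp\chi_c$ we have
\[
|e-e(z_c)|\lesssim s^{-1-2\epsilon}h=s^{\gamma-2\epsilon},\qquad|D^je|\lesssim s^{\gamma-2\epsilon}h^{-j}\quad(j\geq1).
\]
The functions $\omega_c^2/\omega^2-1$ and $B-B(s_c)$ satisfy the $\cS^\gamma$ bounds there, and $|e(z_c)|\lesssim s^{-\epsilon}$. So $H^0\in\cS^{\gamma-2\epsilon}\subset\cS^{\gamma/2}$.

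If $H\in\cS^0$, every amplitude belongs to $R\,\cS^0$. Since $s^\lambda R^2h^{-2}=s^{2\gamma}$, it follows that $I(H)\in\cS^{2\gamma}$. For the same reason, if $H,H'\in\cS^0$ and $k\geq0$,
\begin{equation}\label{Eq.gain}
H-H'\in\cS^k\quad\Longrightarrow\quad\cN(H)-\cN(H')\in\cS^{k+2\gamma}.
\end{equation}

Set $H_0:=0$ and $H_{i+1}:=\cN(H_i)$. Then $H_{i+1}-H_i\in\cS^{\gamma/2+2\gamma i}$. Let $\zeta_0\in C_c^\infty(\R)$ equal $1$ near $0$, and define
\[
H:=\sum_{i\geq0}\zeta_0(s/t_i)\,(H_{i+1}-H_i).
\]
We choose $t_i\downarrow0$ so fast that, for $i\geq1$, the first $i$ seminorms of the $i$-th term in $\cS^{\gamma/2+2\gamma(i-1)}$ are at most $2^{-i}$. Then $H-H_i\in\cS^{\gamma/2+2\gamma i}$ for every $i$. By \eqref{Eq.gain},
\[
H-\cN(H)=(H-H_{i+1})+\big(\cN(H_i)-\cN(H)\big)\in\cS^{\gamma/2+2\gamma(i+1)}
\]
for every $i$. Thus $H-\cN(H)$ is flat.

Now decrease $s_0$ so that $|L_j(H)|\leq w/2$ for all $j$. Then $E[U]-\bar E$ is flat, and
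\[
R^{-2}|U|^2=wN_1+w_0+wN+\sum_jL_j(H)=1-\tr H.\qedhere
\]
\end{proof}

We next estimate $U$. By \eqref{Eq.exponents}, differentiating an amplitude or an exponential costs at most a factor $C\Lambda$.

For the waves in $P$, we have $-\pa^\mu\Phi\pa_\mu\Phi=\omega^2$, and the other terms in \eqref{Eq.Box} are $O(R\omega/s)=O(R^ps^{2\gamma})$. For the waves \eqref{Eq.main_waves} and \eqref{Eq.correctors}, we have
\[
\Box\Phi=0,\qquad-\pa^\mu\Phi\pa_\mu\Phi=\omega_c^2=\omega^2(1+O(s^\gamma)),
\]
and the other terms are $O(R\omega s^{-\epsilon/2}h^{-1})=O(R^ps^{\gamma-\epsilon/2})$. Using Lemma \ref{Lem.H} and \eqref{Eq.exponents}, we conclude that
\begin{equation}\label{Eq.U_bounds}
|D^jU|\lesssim R\Lambda^j,\quad|D^j(|U|^2-R^2)|\lesssim R^{2-\delta}\Lambda^j,\quad|D^j(\Box U-\omega^2U)|\lesssim R^{p-\delta}\Lambda^j.
\end{equation}

\subsection{The exact compatibility condition}

By \eqref{Eq.identity}, \eqref{Eq.adm1} and Lemma \ref{Lem.H}, the functions
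\[
\rho_\nu:=\Box U\cdot\pa_\nu U-\frac{\pa_\nu(s^{-\lambda})}{p+1}=\big(\Div(E[U]-\bar E)\big)_\nu
\]
are flat on $\Omega_3$. We cancel them with $d+1$ further components.

Let $\zeta_1\in C^\infty(\R)$ equal $1$ on $(-\infty,\frac94]$ and $0$ on $[\frac52,\infty)$. Let $\zeta_2\in C_c^\infty(B(0,\frac14))$ have integral $1$. Define
\[
\zeta(s,x):=\int\zeta_1\Big(\frac{\dist(y,K)}s\Big)\,\zeta_2\Big(\frac{x-y}s\Big)\,s^{-d}\dd y.
\]
Then $\zeta=1$ on $\Omega_2$, $\zeta=0$ where $\dist(x,K)\geq\frac{11}4s$, and $|D^j\zeta|\lesssim s^{-j}$. So $\zeta\rho$, extended by zero, is smooth on $\{s<s_0\}$. It vanishes for $s\leq0$ and has bounded support.

For $Y$ with values in $\R^{1+d}$, let $DY$ be the matrix with entries $\pa_\nu Y^\mu$, where $\nu$ labels the rows. Consider the Cauchy problem
\begin{equation}\label{Eq.Y}
\Box Y=-(I+DY)^{-1}\zeta\rho,\qquad(Y,\pa_sY)|_{s=0}=0.
\end{equation}
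This is a semilinear system, with a right side that is smooth for $|DY|<1$. By the classical local theory \cite[Chapter VI]{Hormander}, it has a smooth solution with $|DY|\leq\frac12$ on a closed time interval starting at $s=0$. We decrease $s_0$ so that this interval contains $[0,s_0]$.

Put $X:=z+Y$. All derivatives of $X$ are bounded on $\Omega_2$, and \eqref{Eq.Y} says that $\Box X\cdot\pa_\nu X=-\rho_\nu$ there. We define
\[
u:=(U,X)\quad\text{on }\Omega_2,
\]
and let $Q$ consist of all the components of $u$ other than $P$.

\begin{proof}[Proof of properties (a) and (b)]
We have $\Box u\cdot\pa_\nu u=\Box U\cdot\pa_\nu U-\rho_\nu$, which gives the identity in (a). Also $E[u]-\bar E=(E[U]-\bar E)+E[X]$ is bounded.

Since $\delta\leq1$, we have
\[
|D^j(|X|^2)|\lesssim1\leq R^{2-\delta}\Lambda^j,\qquad|D^j(\Box X-\omega^2X)|\lesssim R^{p-1}\Lambda^j\leq R^{p-\delta}\Lambda^j.
\]
Together with \eqref{Eq.U_bounds}, this gives (b).
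\end{proof}

\subsection{The embedding property}

\begin{proof}[Proof of property (d)]
Put $\tau:=|u(z)-u(z')|/R(s)$, and assume $\tau\leq c_0R(s)^{-\sigma}$. We write $[f]:=f(z')-f(z)$.

By (b), $|u|=(1+o(1))R$ as $s\to0$. So, if $s_0$ is small, the assumption implies $|\log_2(s'/s)|<\frac12$. Choose $n$ with $\psi_n(s)^2\geq\frac12$. In the variable $\log_2s$, the supports of $\psi_n$ and $\psi_{n\pm2}$ are at least $\frac12$ apart. Hence, at both $z$ and $z'$, a component of $P$ with the parity of $n$ consists of the $n$-th wave alone.

The amplitude of that wave is $\gtrsim R(s)$ at $z$, and nonnegative at $z'$. Therefore
\[
\dist([\Phi_{n,\xi}],2\pi\Z)\lesssim\tau\qquad\text{for all $\xi$ in \eqref{Eq.xi}.}
\]
Fix $i$, and take $\xi=\vartheta_n^l\mathbf e_i$. Define
\begin{align*}
A_l&:=[\Phi_{n,\xi}]-[\Phi_{n,-\xi}]=2\omega_n\vartheta_n^l\,(x_i'-x_i),\\
B_l&:=[\Phi_{n,\xi}]+[\Phi_{n,-\xi}]-2[\Phi_{n,0}]=2\int_s^{s'}\Big(\sqrt{\omega^2+\omega_n^2\vartheta_n^{2l}}-\omega\Big)\dd s''.
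\end{align*}
Each $A_l$ and each $B_l$ lies within $C\tau$ of $2\pi\Z$. Also $|B_l|\asymp\omega_n\vartheta_n^{2l}|s'-s|$. Hence
\begin{equation}\label{Eq.descent}
|A_{l-1}|+|B_{l-1}|\lesssim\vartheta_n^{-2}\big(|A_l|+|B_l|\big),\qquad\vartheta_n^{-2}\asymp R(s)^\sigma.
\end{equation}

The choice of $L$ gives $\omega_n\vartheta_n^L=R(s_n)^{(p-1-\sigma L)/2}\to0$ as $n\to\infty$. Since $\Omega_2$ is bounded, $|A_L|+|B_L|\leq\pi$ when $s_0$ is small.

Suppose that $|A_l|+|B_l|\leq\pi$ for some $l$. Then $0$ is a nearest point of $2\pi\Z$ to both numbers, so $|A_l|+|B_l|\leq2C\tau$. If $l\geq1$, \eqref{Eq.descent} then gives
\[
|A_{l-1}|+|B_{l-1}|\leq C'R(s)^\sigma\tau\leq C'c_0\leq\pi,
\]
provided $c_0$ is small. Descending from $l=L$ to $l=0$, we obtain $|A_0|+|B_0|\lesssim\tau$. This holds for every $i$, so $\omega(s)|z-z'|\lesssim\tau$.
\end{proof}

All four properties in Proposition \ref{Prop.map} are now established.

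\section{The lower order potential}\label{Sec.Potential}

In this section we prove Proposition \ref{Prop.potential}. On $\Omega_2$ define
\[
f:=\Box u-|u|^{p-1}u,\qquad\Gamma:=\frac{R^{p+1}-|u|^{p+1}}{p+1}.
\]
By properties (a) and (b), for all $j\geq0$,
\begin{equation}\label{Eq.f}
\pa_\nu\Gamma=f\cdot\pa_\nu u,\qquad|D^jf|\lesssim R^{p-\delta}\Lambda^j,\qquad|D^j\Gamma|\lesssim R^{p+1-\delta}\Lambda^j.
\end{equation}
We need a function $G$ such that
\begin{equation}\label{Eq.jet}
G(u(z))=\Gamma(z),\qquad\nabla G(u(z))=f(z).
\end{equation}
We first solve this problem near one point of the image of $u$.

\begin{lemma}\label{Lem.local}
If $T_0$ is small and $T\leq T_0$, the following holds. Let $\bar z=(\bar s,\bar x)\in\cD$ and $\bar R:=R(\bar s)$. There is a smooth function $G_{\bar z}$ on the ball $\mathcal B_{\bar z}:=B(u(\bar z),c_0\bar R^{1-\sigma})$ with
\[
|\nabla^jG_{\bar z}|\lesssim\bar R^{\,p+1-\delta-(1-\sigma)j}\qquad\forall\ j\geq0,
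\]
which satisfies \eqref{Eq.jet} at every $z\in\cD$ with $u(z)\in\mathcal B_{\bar z}$.
\end{lemma}

\begin{proof}
Put $\bar\omega:=\omega(\bar s)$. Since $\bar\omega\bar s$ is large, the ball $\{|z-\bar z|\leq1/\bar\omega\}$ lies in $\Omega_2$, and $s\asymp\bar s$ on it. Let
\[
\hat P(y):=\bar R^{-1}P(\bar z+y/\bar\omega),\qquad|y|\leq1.
\]
By (c), all derivatives of $\hat P$ are bounded uniformly in $\bar z$. Moreover, the differential of $\hat P$ at $0$ has a uniformly bounded left inverse $\mathsf L$.

Apply the inverse function theorem to $\Psi(y):=\mathsf L(\hat P(y)-\hat P(0))$. We obtain radii $r_0,r_1\in(0,1)$, independent of $\bar z$, such that $\Psi$ is injective on $B(0,r_0)$ and its image contains $B(0,r_1)$. The derivatives of $\Psi^{-1}$ on $B(0,r_1)$ are uniformly bounded.

For $v=(v_1,v_2)\in\mathcal B_{\bar z}\subset\R^{m_1}\times\R^{m_2}$, set
\[
\pi(v):=\bar z+\bar\omega^{-1}\Psi^{-1}\big(\mathsf L(v_1/\bar R-\hat P(0))\big).
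\]
This is well defined for small $T_0$, since the argument of $\Psi^{-1}$ is $O(\bar R^{-\sigma})$. For $j\geq1$ we have $|\nabla^j\pi|\lesssim\bar\omega^{-1}\bar R^{-j}$. Define
\[
G_{\bar z}(v):=\Gamma(\pi(v))+f(\pi(v))\cdot\big(v-u(\pi(v))\big).
\]
As $\Lambda=\omega R^\sigma$, each derivative of $\Gamma\circ\pi$, $f\circ\pi$ or $u\circ\pi$ costs at most a factor $C\bar R^{\sigma-1}$. Also $|v-u(\pi(v))|\lesssim\bar R$. The stated bounds follow from (b) and \eqref{Eq.f}.

Now let $z\in\cD$ and $u(z)\in\mathcal B_{\bar z}$. By (d), $\bar\omega|z-\bar z|\lesssim\bar R^{-\sigma}$, which is less than $r_0$ for small $T_0$. The injectivity of $\Psi$ gives $\pi(u(z))=z$. Hence $G_{\bar z}(u(z))=\Gamma(z)$, and by \eqref{Eq.f},
\[
\nabla G_{\bar z}(u(z))=f(z)+\big(\pa_\nu\Gamma-f\cdot\pa_\nu u\big)(z)\,\nabla\pi^\nu(u(z))=f(z).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop.potential}]
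Apply Lemma \ref{Lem.partition} on $\R^m$ with $\varrho(v):=c_1(1+|v|)^{1-\sigma}$, where $c_1>0$ is small. Denote the squares of the resulting functions by $\phi_i$. They form a partition of unity with bounded overlap, which does not depend on $T$.

Let $\mathcal I$ be the set of indices $i$ for which $\supp\phi_i$ meets $u(\cD)$. For $i\in\mathcal I$, choose $z_i\in\cD$ with $u(z_i)\in\supp\phi_i$, and write $R_i$ for the value of $R$ at $z_i$. We have $|u(z_i)|=(1+o(1))R_i$. So, if $c_1$ and $T_0$ are small, then $\supp\phi_i\subset\mathcal B_{z_i}$, and $R_i/2<|v|<2R_i$ on $\mathcal B_{z_i}$. Define
\[
G:=\sum_{i\in\mathcal I}\phi_i\,G_{z_i}.
\]

The sum is locally finite, so $G$ is smooth. It vanishes for $|v|\leq R(T)/2$, because $R_i\geq R(T)$. Lemma \ref{Lem.local} and the bound $|\nabla^j\phi_i|\lesssim|v|^{-(1-\sigma)j}$ give \eqref{Eq.G}, with constants independent of $T$.

Finally, let $z\in\cD$. Every $\phi_i$ whose support contains $u(z)$ has $i\in\mathcal I$. Hence $\sum_{i\in\mathcal I}\phi_i=1$ near $u(z)$. Each corresponding $G_{z_i}$ satisfies \eqref{Eq.jet} at $z$, and therefore so does $G$. By the definitions of $f$ and $\Gamma$, this means that
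\[
\Box u=|u|^{p-1}u+\nabla G(u),\qquad F(u)=\frac{s^{-\lambda}}{p+1}\qquad\text{on }\cD.\qedhere
\]
\end{proof}

\end{document}
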